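\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bz}{\mathbf z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2.}}

\begin{document}

\title[A rigid body in a hard sphere gas]{The Ornstein--Uhlenbeck limit for a rigid body in a hard sphere gas, with a mass ratio polynomial in the number of atoms}
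\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a convex rigid body of mass $1$ in a gas of $N$ hard discs of mass $\alpha^2$, near equilibrium and in the Boltzmann--Grad scaling. Bodineau, Gallagher and Saint-Raymond proved that its velocity converges to an Ornstein--Uhlenbeck process if $\alpha\to0$ and $\alpha^4\log\log N\to\infty$. We prove this convergence for $N^{-c}\le\alpha\ll1$, under a condition on the shape which every analytic body satisfies. The convergence fails if $N\alpha^2$ stays bounded.

The proof uses no long-time expansion. A shadowing argument shows that a tiny noise can be added to the dynamics without changing its statistics. Finitely many collisions then amplify this noise enough to erase the memory of the gas.
\end{abstract}

\maketitle

\section{Introduction}

To derive Brownian motion from Newton's laws, one has to show that a heavy body forgets the past of the gas around it. For non-interacting atoms this was done by Holley \cite{Ho} in one dimension, and by D\"urr, Goldstein and Lebowitz \cite{DGL1,DGL2} for a ball and for a convex body. Bodineau, Gallagher and Saint-Raymond \cite{BGS} obtained the same kind of limit, an Ornstein--Uhlenbeck process, in a gas of $N$ hard discs which collide with each other. If $\alpha^2$ is the mass ratio, the body relaxes over $\alpha^{-1}$ mean free times of the gas, and their proof requires $\alpha^4\log\log N\to\infty$.

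The double logarithm comes from the pruning of collision trees introduced in \cite{BGS16}. Foug\`eres \cite{Fo} greatly improved the error terms of that method, on the same time scale. Deng, Hani and Ma \cite{DHM} derived the nonlinear Boltzmann equation on any fixed interval where its solution is regular. Times which are a power of the density have been reached for non-interacting backgrounds \cite{LT,MS,BLB}. We know of no such result for interacting hard spheres, where a growing number of mean free times soon allows every atom to influence every other one.

In this paper we reach polynomial times for the model of \cite{BGS}, by exploiting the instability of the dynamics.

\subsection{The microscopic model}

Let $\Sigma\subset\R^2$ be a smooth convex body with positive curvature, whose center of mass is an interior point taken as the origin. Write $n(\phi)=(\cos\phi,\sin\phi)$, and let $H(\phi)=\max_{y\in\Sigma}y\cdot n(\phi)$ be its support function. The unit torus $\mathbb T^2$ contains $N$ atoms of diameter $\eps$ and mass $\alpha^2$, and a rigid body $X+\ell R_\Theta\Sigma$ of mass $1$ and moment of inertia $I\ell^2$. Here $R_\Theta$ is the rotation of angle $\Theta$ and
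$$N\eps=1,\qquad \ell=\eps/\alpha .$$
We use the rescaled velocities of \cite{BGS}, so that between collisions
$$\dot x_i=v_i/\alpha,\qquad \dot X=V,\qquad \dot\Theta=\Omega/\ell .$$
We set $P=(V,\Omega)$, $Y=(X,\Theta,P)$ and $w=|V|+|\Omega|$.

\subsection{Laws of motion}

Atoms collide elastically with each other. An atom $(x,v)$ touches the body, with normal $n=n(\phi)$, when $x=X+\ell r(\phi,\Theta)$, where
$$r(\phi,\Theta)=\big(H(\psi)+\tfrac\alpha2\big)n+H'(\psi)n^\perp,\qquad\psi=\phi-\Theta .$$
The arc length on this curve is $\varrho(\psi)d\psi$, with $\varrho=H+H''+\alpha/2$. The collision is incoming if
$$b:=v\cdot n-\alpha\big(V\cdot n-\Omega H'(\psi)\big)<0 ,$$
and the outgoing velocities are
\begin{equation}\label{laws}
v'=v-\frac{2b}{1+A}\,n,\qquad P'=P+\frac{2\alpha b}{1+A}\,e,
\end{equation}
with $e=(n,-H'/I)$ and $A=\alpha^2(1+H'^2/I)$. The flow is defined for almost every initial configuration; see \cite[Section 1]{BGS}.

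\subsection{Initial data}

Fix $\beta>0$. Let $M_\beta(v)$ be the Gaussian density proportional to $e^{-\beta|v|^2/2}$, and $\bar M(Y)$ the probability density proportional to $e^{-\beta(|V|^2+I\Omega^2)/2}$. For $n\le N$, let $\pi_n=\bar M\otimes M_\beta^{\otimes n}$, with uniform positions. The Gibbs measure $\mu_n$ is $\pi_n$ conditioned on the absence of overlaps, an event of probability $\cZ_n$. It is invariant. The system starts from the probability measure proportional to $g_0(Y)\mu_N$, where $g_0\bar M$ is a fixed probability density.

\subsection{Main result}

Let $L$ be the perimeter of $\Sigma$, and put
$$\gamma=\Big(\frac8{\pi\beta}\Big)^{1/2},\qquad \cK=\int_0^{2\pi}H'^2(H+H'')\,d\psi .$$
The limit is the Ornstein--Uhlenbeck process $(\mathcal V,\mathcal W)$ whose generator is that of \cite[Theorem 1.2]{BGS}:
\begin{equation}\label{generator}
\cL=\gamma\Big[\frac L2\Big(\frac1\beta\Delta_V-V\cdot\nabla_V\Big)+\frac{\cK}{I}\Big(\frac1{\beta I}\partial_\Omega^2-\Omega\,\partial_\Omega\Big)\Big].
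\end{equation}
The shape enters the assumptions through
$$\fm(s)=\big|\{\psi\in[0,2\pi]:\ 0<H''(\psi)<s\}\big| .$$

\begin{thm}\label{main}
There is a universal constant $c_0>0$ with the following property. Assume that $N\to\infty$ and $\alpha\to0$, with
\begin{equation}\label{range}
\alpha\ge N^{-c_0},\qquad \fm(N^{-1/10})=o(\alpha^2).
\end{equation}
Then for every $T>0$ the process $(X,V,\Omega)$ converges in law on $[0,T]$, in the Skorokhod topology, to $(\mathcal X,\mathcal V,\mathcal W)$. Here $(\mathcal V,\mathcal W)$ has generator $\cL$, $d\mathcal X=\mathcal V\,dt$, and the initial law is the marginal of $g_0\bar M$.
\end{thm}

If $H''$ has only simple zeros, then $\fm(s)\le Cs$. If $\partial\Sigma$ is analytic, then $H''$ vanishes identically or has zeros of finite order, so that $\fm(s)\le Cs^{c'}$ for some $c'>0$. Since we take $c_0\le1/200$, this gives the following.

\begin{cor}
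If $\partial\Sigma$ is analytic, there is $c=c(\Sigma)>0$ such that the convergence holds whenever $\alpha\to0$ and $\alpha\ge N^{-c}$. One can take $c=c_0$ for a centered disc, and for every smooth body such that $H''$ has only simple zeros.
\end{cor}

A polynomial lower bound on $\alpha$ cannot be avoided.

\begin{thm}\label{obstruction}
Let $g_0=1$. If $N\alpha^2$ stays bounded, then for $T$ large enough $V$ does not converge in law to $\mathcal V$ on $[0,T]$. If $N\alpha^2\to0$, then $V(t)-V(0)\to0$ in $L^2$ for every $t$.
\end{thm}

These results do not determine the critical exponent: the constant $c_0$ given by our proof is much smaller than $1/2$. The second condition in \eqref{range} is not needed in the range of \cite{BGS}. We return to both points in Section \ref{conclusion}.

\section{Equilibrium estimates and structure of the proof}

\subsection{Scales}

The mean free time of an atom is of order $\alpha$, and the body is hit at a rate of order $\alpha^{-2}$. We use the scales
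$$\tau=\alpha^{3/2},\qquad h\in[\tfrac12\eps^{3/4},\eps^{3/4}],\qquad\rho=\eps^{7/10},\qquad\zeta=\eps^{J+1/10},$$
where $h$ divides $\tau$. We write $t_j=jh$, and enlarge $T$ slightly to make it a multiple of $\tau$. The universal integer $J$ is fixed in Section \ref{shadowing}. The constant $c_0\le1/200$ is then chosen in Section \ref{separation}.

Multiplicative constants may depend on $\Sigma,I,\beta,T$ and on a test function. The exponents in $\eps^{\pm C}$, $\alpha^{\pm C}$ and $\log^CN$ are universal. Note that $\ell=o(\rho)$, and that a particle with rescaled speed at most $\log N$ moves by $o(\rho)$ in a time $2h$.

\subsection{Equilibrium estimates}

A new atom is excluded from an area at most $C(N\eps^2+\ell^2)$. Hence, for $n<N$,
\begin{equation}\label{Z}
1-C\eps\le\cZ_{n+1}/\cZ_n\le1,\qquad\text{and so}\qquad c\le\cZ_N\le\cZ_n\le1 .
\end{equation}
In particular $\mu_n\le C\pi_n$ for $n\le N$. The marginal of $\mu_N$ in $Y$ is $\bar M\,(1+O(N\ell^2))$, and $N\ell^2\to0$.

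By invariance of $\mu_n$, the mean number per unit time of atom--body collisions whose incoming configuration lies in a set $S$ is at most
\begin{equation}\label{flux}
C\alpha^{-2}\int\mathbf 1_S\,b_-M_\beta(v)\,d\psi\,dv\,d\pi_{n-1}.
\end{equation}
The same holds for outgoing configurations, with $b_+$, and there is an analogous formula for pairs of atoms. By the Gaussian decay, with probability $1-O(\eps^{10})$,
\begin{equation}\label{speeds}
w\le\log N\quad\text{and}\quad\max_i|v_i|\le\log N\qquad\text{throughout }[0,T].
\end{equation}

The next lemma, a variant of \cite[Proposition 3.1]{BGS}, is proved in Appendix~\ref{appB}.

\begin{lem}\label{direct}
There is a constant $C_*$ such that, for the body and a single atom moving in the plane, a collision with incoming velocities satisfying $|v|>C_*\alpha w$ is the only collision, in the past and in the future.
\end{lem}

We call a collision \emph{slow} if $|v|\le C_*\alpha w$. For a given state of the body, slow collisions have rate
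\begin{equation}\label{slow}
\alpha^{-2}\int_{\rm slow}b_-M_\beta(v)\,\varrho\,d\psi\,dv\le C\alpha w^3 .
\end{equation}

\subsection{Structure of the proof}

We define the \emph{kicked dynamics} by rotating $V$ through an angle $\omega_k\in[0,\zeta]$ at each time $k\tau$, $k\ge1$. Paths are right-continuous. The kicks preserve $\mu_n$, so the estimates above hold for the kicked dynamics as well.

\begin{prop}\label{propshadow}
For any choice of the angles, the true and the kicked dynamics, both started from $\mu_N$, can be coupled so that with probability $1-o(1)$ the two states of the body differ by at most $\eps$ at all times $t_j\le T$. The error is uniform in the angles.
\end{prop}

This is proved in Section \ref{shadowing}. It allows us to take the $\omega_k$ independent and uniform on $[0,\zeta]$, which turns the whole system into a Markov process. It remains to see that a kick makes the body forget the configuration of the gas. For this we follow two copies, with the same initial configuration and independent kicks, for a time $2\tau$. This is a small fraction of a mean free time. Section \ref{copies} compares the two bodies with an explicit Markov chain. Section \ref{separation} shows that in this chain they separate after $J$ collisions. Section \ref{limit} concludes with a martingale argument.

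Several ingredients are classical. Shadowing and its use for random perturbations come from hyperbolic dynamics \cite{Bo,Ki}. The positivity behind Lemma \ref{inverse} is, for atom--atom collisions, that of semi-dispersing billiards \cite{SC}. Chernov and Dolgopyat \cite{CD} used hyperbolicity to obtain the diffusion of a heavy disc hit by one light particle. Running two copies in the same environment is a standard device for quenched limit theorems \cite{BS,To}. Our cluster bound follows \cite{BGSS}, and the comparison of the dynamics with and without one atom is also used in \cite{BLB}.

\section{Shadowing of the kicked dynamics}\label{shadowing}

\subsection{Regular trajectories}

In the coordinates
$$q=(\alpha x_1,\dots,\alpha x_N,X,\sqrt I\ell\Theta),\qquad p=\dot q=(v_1,\dots,v_N,V,\sqrt I\Omega),$$
the dynamics is a billiard flow with specular reflection in a flat torus. The domain is defined by the positivity of the \emph{gaps}, which are $g=|x_i-x_j|-\eps$ and
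\begin{equation}\label{gap}
g=\max_\phi g_\phi,\qquad g_\phi=(x_i-X)\cdot n(\phi)-\ell\big(H(\phi-\Theta)+\tfrac\alpha2\big).
\end{equation}
Where $|g|\le\eps/2$, a gap is smooth, $|\nabla g|\ge1$, and its derivatives of order at most $4$ are bounded by $\eps^{-C}$. Under \eqref{speeds} we have $|p|\le\eps^{-1}$. Along free flight this gives $|\dot g|\le\eps^{-2}$, and $|\ddot g|\le\eps^{-4}$ where $|g|\le\eps/2$.

Choose $\delta\in[\frac12\eps^{23},\eps^{23}]$ dividing $h$, and let $m=T/\delta$. A trajectory of the true dynamics is \emph{regular} if it satisfies \eqref{speeds} and the following two conditions.

\begin{itemize}
\item[(R1)] At each time $j\delta\le T$, all gaps exceed $\eps^{30}$, at most one is below $\eps^{20}$, and this one satisfies $|\dot g|\ge\eps^8$.
\item[(R2)] Each atom--body collision occurs in $[h,T-h]$, is not slow, and satisfies $|b|\ge\eps^{1/10}$ and $H''(\psi)\notin(0,\eps^{1/10})$. At that time no other atom is within distance $3\rho$ of $X$.
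\end{itemize}

Given $q$, the variable $\dot g=\nabla g\cdot p$ is Gaussian with variance at least $1/\beta$. Since $\mu_N\le C\pi_N$, condition (R1) fails with probability at most
$$C\delta^{-1}\big(N^2\eps^{30}+N^4\eps^{40}+N^2\eps^{28}\big)=O(\eps^3).$$
By \eqref{flux} and \eqref{slow}, condition (R2) fails with probability at most
$$C\alpha^{-2}\big(h+\alpha^3+\eps^{1/5}+\fm(\eps^{1/10})+N\rho^2\big)=o(1).$$
So regular trajectories have probability $1-o(1)$. By Lemma \ref{direct} they have the following isolation property:
\begin{equation}\label{isolation}
\text{\parbox{.8\textwidth}{within time $2h$ of an atom--body collision, neither the body nor this atom has any other collision.}}
\end{equation}

Let $F$ be the flow at time $\delta$, and let $z_j=(q_j,p_j)=F^j(z_0)$ be a regular trajectory. During one step a gap varies by at most $\eps^{21}$, and the derivative of a small gap varies by at most $\eps^{19}$ in free flight. So each step contains at most one collision. At this collision $|\dot g|\ge\eps^9$, and the gaps exceed $\eps^{30}$ at both ends of the step. The implicit function theorem shows that $F$ is smooth on a ball of radius $\eps^{C}$ around $z_j$, with first and second derivatives bounded by $\eps^{-C}$.

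For sequences $\bz=(z_0,\dots,z_m)$ close to this trajectory, define
$$\Psi_\omega(\bz)=\Big(q_0,\ \big(z_{j+1}-\mathcal R_{j+1}F(z_j)\big)_{0\le j<m},\ q_m\Big).$$
Here $\mathcal R_j$ is the kick at time $j\delta$, or the identity if there is none. The kicked orbits are the sequences for which the middle component vanishes, and $\Psi_0$ corresponds to the true dynamics. All dimensions are at most $\eps^{-C}$, so the choice of norms is irrelevant.

\subsection{The linearized boundary value problem}

\begin{lem}\label{inverse}
On a regular trajectory, $\|D\Psi_0(\bz)^{-1}\|\le\eps^{-C}$.
\end{lem}

\begin{proof}
\step{1}{The index form} At a collision, $p^+=Rp=p+\lambda\nabla g$, where $R$ is the reflection in the tangent hyperplane and $\lambda=2|\nabla g\cdot p|/|\nabla g|^2$. For a variation $\xi$ of the position just before the collision, the variation of the collision point is
$$\bar\xi=\xi-\frac{\nabla g\cdot\xi}{\nabla g\cdot p}\,p .$$
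Differentiating the collision law gives $\xi^+=R\xi$ and $\dot\xi^+=R\dot\xi+(\partial_{\bar\xi}R)p$. The vector $(\partial_{\bar\xi}R)p$ is orthogonal to $p^+$, and equals $\lambda\nabla^2g\,\bar\xi$ modulo $\nabla g$. For any $\eta$, the vector $R\eta$ equals $\bar\eta$ modulo $p^+$. Hence
$$R\dot\xi^+=\dot\xi+Q\xi,\qquad Q(\xi,\eta)=\lambda\nabla^2g(\bar\xi,\bar\eta),\qquad\|Q\|\le\eps^{-C}.$$
Let $\mathcal H$ be the space of piecewise $H^1$ fields which vanish at times $0$ and $T$, satisfy $\xi^+=R\xi^-$ at collisions, and are continuous elsewhere. Give it the norm $\|\xi\|^2=\int|\dot\xi|^2$. Unfolding the reflections identifies it with $H^1_0$. The linearized dynamics is the Euler equation of
$$\cQ(\xi)=\|\xi\|^2+\sum_kQ_k(\xi^-,\xi^-),$$
where $k$ runs over all collisions.

\step{2}{The sign of the collision terms} An atom--atom gap is convex, so that $Q_k\ge0$. At an atom--body collision with normal $n(\phi)$, the function $g-g_\phi$ is nonnegative and vanishes at the collision point. Its Hessian there is therefore nonnegative. Since $\nabla^2g_\phi=-\ell H''(\psi)\,d\Theta^2$ and $\lambda=2\alpha|b|/(1+A)$, we obtain
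$$Q_k=Q_k^+-\kappa_kl_k^2,\qquad Q_k^+\ge0,\qquad l_k(\xi)=\ell\,d\Theta(\bar\xi),\qquad\kappa_k=\frac{2\alpha^2|b|H''(\psi)}{(1+A)\eps}.$$
Let $\mathcal N$ be the set of collisions with $\kappa_k>0$. By (R2),
\begin{equation}\label{kappa}
\kappa_k\ge\alpha^2\eps^{-4/5}\gg h^{-1}\qquad\text{for }k\in\mathcal N .
\end{equation}

Now vary $\Theta$, keeping the atom at $X+\ell r(\phi,\Theta)$ and all other coordinates fixed. Along this curve $g=g_\phi=0$. Its tangent vector $\mathbf e_k$, normalized by $d\Theta(\mathbf e_k)=1/\ell$, therefore satisfies
$$R\mathbf e_k=\mathbf e_k,\qquad Q_k^+(\mathbf e_k,\mathbf e_k)=0,\qquad l_k(\mathbf e_k)=1,\qquad|\mathbf e_k|\le C .$$
If $s_k$ is the time of the collision, put $\xi_k(t)=(1-|t-s_k|/h)_+\mathbf e_k$. By \eqref{isolation}, these fields have disjoint supports, and the other collisions in the support of $\xi_k$ involve other coordinates. Thus $\xi_k\in\mathcal H$ and $\|\xi_k\|^2\le C/h$. For $k\in\mathcal N$, \eqref{kappa} gives
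$$\cQ(\xi_k)=\|\xi_k\|^2-\kappa_k\le-\|\xi_k\|^2 .$$

So $\cQ\le-\|\cdot\|^2$ on a subspace of dimension $|\mathcal N|$. On the subspace where $l_k=0$ for all $k\in\mathcal N$, which has codimension at most $|\mathcal N|$, we have $\cQ\ge\|\cdot\|^2$. By the min-max principle, the self-adjoint operator representing $\cQ$ has no spectrum in $(-1,1)$. Its inverse has norm at most $1$.

\step{3}{Conclusion} Let $D\Psi_0(\bz)\mathbf u=f$ with $|f|\le1$. Propagate each $u_j$ over one step by the linearized flow. This gives a field $\xi$ which solves the linearized equation, except for jumps of $(\xi,\dot\xi)$ at the times $j\delta$. These jumps and the boundary values of $\xi$ are the components of $f$. In the unfolded frame, subtract the sum $\xi^0$ of a step function and an affine function, so as to remove the jumps and boundary values of $\xi$. Then $\xi-\xi^0\in\mathcal H$, and the linear form $\cQ(\xi-\xi^0,\cdot)$ has norm at most $\eps^{-C}$.

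Step 2 bounds $\|\xi-\xi^0\|$, and hence $\sup|\xi|$, by $\eps^{-C}$. In the unfolded frame $\dot\xi$ is piecewise constant, with total variation at most $\eps^{-C}$. So $\sup|\dot\xi|\le\eps^{-C}$ as well. Therefore $|\mathbf u|\le\eps^{-C}$, which proves the lemma because $D\Psi_0$ is a square matrix.
\end{proof}

\subsection{Proof of Proposition \ref{propshadow}}

On a ball of radius $\eps^C$ around a regular trajectory $\bz$, the second derivatives of $\Psi_\omega$ are bounded by $\eps^{-C}$, and $\Psi_\omega-\Psi_0$ is $O(\zeta\eps^{-C})$ in $C^1$. These exponents do not depend on $J$. By Lemma \ref{inverse}, both maps are injective on a smaller ball of radius $\eps^{C'}$. If $J$ is a large enough universal integer, which we now fix, that ball contains a unique $\bz'$ with
$$\Psi_\omega(\bz')=\Psi_0(\bz),\qquad\text{and}\qquad|\bz'-\bz|\le\zeta\eps^{-C}\le\eps^3 .$$
This is a kicked orbit with the same initial and final positions as $\bz$. Put $\Gamma(z_0)=z_0'$.

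The map $\Gamma$ is locally smooth. It is also injective on regular data. Indeed, two regular trajectories with the same image are both close to $\bz'$ and have the same value of $\Psi_0$.

The map $\bz\mapsto\big(z_0,(z_{j+1}-\mathcal R_{j+1}F(z_j))_j\big)$ is triangular with determinant $1$. Hence $|\det D\Psi_\omega|$ is the Jacobian of $z_0\mapsto(q_0,q_m)$ along kicked orbits, and likewise for $\omega=0$. Consequently
$$|\det D\Gamma|=\frac{|\det D\Psi_0(\bz)|}{|\det D\Psi_\omega(\bz')|}=1+O(\zeta\eps^{-C}).$$
Here we used $\|D\Psi_0(\bz)^{-1}D\Psi_\omega(\bz')-\mathrm{Id}\|\le\zeta\eps^{-C}$ and the polynomial bound on the dimension. The ratio of the Gibbs densities at $z_0$ and $z_0'$ is also $1+O(\zeta\eps^{-C})$.

So $\Gamma$ maps the restriction of $\mu_N$ to regular data to a measure which is $o(1)$-close to $\mu_N$ in total variation. This provides the coupling. \qed

\section{Two copies of the kicked dynamics}\label{copies}

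Let $Z^1,Z^2$ be two copies of the kicked dynamics on $[0,2\tau]$. They start at time $0^-$ from the same configuration, with law $\mu_N$, and each has its own kicks at the times $0,\tau,2\tau$. In this section the angles are fixed. We write $Y^r_j$ for the state of the body in copy $r$ at time $t_j$, and $\bY_j=(Y_i^1,Y_i^2)_{i\le j}$.

\subsection{The comparison chain}

Let
$$\cS=\{Y:\ w\le\alpha^{-1/100},\ |\Omega|\ge\eps^{1/10}\}.$$
By \eqref{flux}, both bodies stay in $\cS$ on $[0,2\tau]$ with probability $1-O(\alpha^{10})$.

For $Y\in\cS$, let $U(Y)$ be the set of atom states $a=(x,v)$, with $|v|\le\log N$ and not overlapping the body, which hit it within time $h$ under free motion. For $Y\notin\cS$, put $U(Y)=\emptyset$. Every atom of $U(Y)$ is within distance $\rho$ of $X$.

Let $\nu(da)=NM_\beta(v)\,dx\,dv$. We parametrize $U(Y)$ by $v$ and by the time $s\in(0,h]$ and angle $\psi$ of the first contact. Then
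\begin{equation}\label{nu}
\nu(da)=\alpha^{-2}\,b_-M_\beta(v)\varrho(\psi)\,ds\,d\psi\,dv .
\end{equation}
By Lemma \ref{direct}, all incoming, non-slow parameters with $|v|\le\log N$ occur. Thus $ch\alpha^{-2}\le\nu(U(Y))\le Ch\alpha^{-2}$ for $Y\in\cS$.

The \emph{ideal chain} has the same initial law as $(Y_0^1,Y_0^2)$, and the following transitions. From $(Y^1,Y^2)$, draw one atom $a$ according to the sub-probability measure $\nu$ restricted to $U(Y^1)\cup U(Y^2)$. With the remaining probability, draw nothing. Body $r$ then evolves for a time $h$, alone with $a$ if $a\in U(Y^r)$ and freely otherwise. Finally apply the kicks, if any. Each body by itself is a Markov chain.

\begin{prop}\label{TV}
The law of $(Y_j^1,Y_j^2)_{t_j\le2\tau}$ is within $C\alpha^{10}$ of the law of the ideal chain, in total variation.
\end{prop}

\subsection{Adding one atom}

Fix $t=t_j$. Given a configuration $z$ of the body and $n$ atoms, its \emph{folded run} goes backward from $t$ to $0^-$, undoing the kicks of copy 1, and then forward to $t$ with the kicks of copy 2. Let $\cT z$ be the final configuration, and $\bY(z)$ the list of the states of the body at the grid times. The map $\cT$ preserves $\mu_n$, and
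$$Z^2(t)=\cT Z^1(t),\qquad\bY_j=\bY(Z^1(t)).$$
A group of atoms which meets no other particle simply retraces its path.

The \emph{collision graph} of a run joins the particles which have collided. Put $\theta=\tau/\alpha=\alpha^{1/2}$. The following bounds are proved in Appendix \ref{appA}.

\begin{lem}\label{cluster}
{\rm(i)} Fix the velocities of $k$ atoms, with $\cE=\sum|v_i|^2$, and the position of one of them, called $a$. Run them backward for a time $t$ without the body, once with $a$ and once without. The set of positions of the other atoms for which the union of the two collision graphs is connected has measure at most
$$\frac{(C\theta\eps k^{3/2}\cE^{1/2})^{k-1}}{(k-1)!}.$$

{\rm(ii)} For $n\le N$, let $\cB(z)$ be the component of the body in the collision graph of the folded run. Then $|\cB(z)|\le\alpha^{-1}+\log N+1$, outside a set of $\mu_n$-measure $O(\eps^{10})$.
\end{lem}

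Say that the pair $(z,a)$ is \emph{good} if $z\cup a$ has no overlap and
$$\cT(z\cup a)=\cT z\cup a,\qquad\bY(z\cup a)=\bY(z).$$
Otherwise it is \emph{bad}.

\begin{lem}\label{insertion}
Denoting by $Y$ the state of the body in $z$, we have
$$\int\mu_{N-1}(dz)\Big(\int_{U(Y)}\mathbf 1_{\rm bad}\,\nu(da)+\frac1N\int\mathbf 1_{\rm bad}\,\nu(da)\Big)\le\eps\alpha^{-3}\log^CN .$$
\end{lem}

\begin{proof}
\step{1}{Reduction to a small cluster} Overlaps contribute $O(\eps)$. Otherwise, perform the folded runs of $z$ and $z\cup a$ simultaneously, and follow the growing union of their collision graphs. If $a$ is never connected to the body, the pair is good. Indeed the component of $a$ retraces its path in both runs, and the rest of the system does the same thing in both.

Suppose that $a$ does become connected to the body. Let $\cA$ be the component of $a$ just before this happens, and $z'=z\setminus\cA$. Almost surely no two mergers are simultaneous. Up to that moment $\cA$, $\cA\setminus a$ and $z'$ evolve autonomously. Therefore:
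\begin{itemize}
\item[(a)] $\cA$ is connected in the sense of Lemma \ref{cluster}(i);
\item[(b)] at some time in $[0,t]$, a trajectory of the autonomous backward run of $\cA$ or $\cA\setminus a$ is within $C\ell$ of the backward or forward trajectory of a member of $\cB(z')$.
\end{itemize}

We sum over $k=|\cA|$ and over the at most $N^{k-1}/(k-1)!$ choices of labels. By \eqref{Z}, we may integrate $z'$ under $\mu_{N-k}$ and the atoms of $\cA\setminus a$ independently of $z'$, at the cost of a constant. By Lemma \ref{cluster}(i), the total weight of (a), integrated against the $k$ Maxwellians, is at most $(C\theta)^{k-1}$. The bound $C(C\theta)^{k-1}$ holds with an extra factor $e^{\beta\cE/4}$.

Since $\theta\to0$, an error $O(\eps^{9})$ allows us to assume the following:
\begin{itemize}
\item $k\le\log N$ and $\cE\le\log^3N$;
\item the folded run of $z'$ satisfies the speed bounds in \eqref{speeds};
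\item $|\cB(z')|\le\alpha^{-1}+\log N+1$.
\end{itemize}
All rescaled speeds are then at most $\Lambda=\log^2N$, and (b) involves at most $C\alpha^{-1}\Lambda$ pairs of trajectories. For one of these pairs, (b) forces a distance at most $C\Lambda\ell$ at one of the times $t-i\eps$, $0\le i\le t/\eps$.

\step{2}{An atom about to hit the body} In the first integral, \eqref{nu} is bounded by $C\alpha^{-2}\log N\,M_\beta(v)\,ds\,d\psi\,dv$. Fix $z'$, $s$ and $\psi$. This fixes the point through which the free path of $a$ passes at time $t+s$.

Let $\bar v$ be the mean velocity of $\cA$. Under the Maxwellians it is independent of the relative velocities and has density at most $Ck$. Condition (a) depends only on relative positions and velocities, which we also fix. By Galilean invariance, the trajectories of $\cA$ and $\cA\setminus a$ then have the form
$$x(t')=\tilde x(t')+(t'-t-s)\,\bar v/\alpha ,$$
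where $\tilde x$ does not depend on $\bar v$. The trajectories of $z'$ do not depend on $\bar v$ either.

Taking periodic images into account, the condition at time $t-i\eps$ confines $\bar v$, with $|\bar v|\le\Lambda$, to at most $C\Lambda^2$ discs of radius $C\Lambda\eps/(s+i\eps)$. For $s\ge\eps$, the areas sum over $i$ to at most $C\Lambda^4\eps/s$. The first integral is thus bounded by
$$\alpha^{-3}\log^CN\sum_k(C\theta)^{k-1}\int_0^h\min(1,\eps/s)\,ds\le\eps\alpha^{-3}\log^CN .$$

\step{3}{A typical atom} In the second integral the position of $a$ is uniform, and we translate $\cA$ instead. For each pair of trajectories, the translations satisfying (b) have area at most $C(\tau/\eps)(\Lambda\ell)^2\le\eps\alpha^{-2}\Lambda^2$. The same bound follows.
\end{proof}

\subsection{Proof of Proposition \ref{TV}}

Let $O^r_j$ be the set of atoms of $Z^r(t_j)$ which lie in $U(Y^r_j)$. We call an error \emph{negligible} if it is $O(h\alpha^{10})$. The bound of Lemma \ref{insertion} is negligible. For any function $\Phi$ with $|\Phi|\le2$, exchangeability gives
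$$\E\sum_{a\in O_j^1}\Phi(\bY_j,a)=\frac{\cZ_{N-1}}{\cZ_N}\int\mu_{N-1}(dz)\int_{U(Y)}\mathbf 1_{\text{no overlap}}\,\Phi\big(\bY(z\cup a),a\big)\,\nu(da).$$
By the first part of Lemma \ref{insertion}, we may replace $\bY(z\cup a)$ by $\bY(z)$. By the second part and \eqref{Z}, the laws of $\bY$ under $\mu_{N-1}$ and $\mu_N$ differ by a negligible amount. Hence
\begin{equation}\label{mean}
\E\sum_{a\in O_j^1}\Phi(\bY_j,a)=\E\int_{U(Y^1_j)}\Phi(\bY_j,a)\,\nu(da)+O(h\alpha^{10}).
\end{equation}

The same computation shows that the following two expectations are negligible.
\begin{itemize}
\item The mean number of $a\in O^1_j$ which are not also atoms of $Z^2(t_j)$. Such an atom corresponds to a bad pair.
\item The mean number of $a\in O^1_j$ such that $O_j^1\cup O_j^2$ has another element. For a good pair, this requires $z$ or $\cT z$ to have an atom in its own set $U$. That event has probability at most $Ch\alpha^{-2}$, so the contribution is $O(h^2\alpha^{-4})$.
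\end{itemize}
All these statements also hold with the two copies exchanged.

Next, in each copy, the following events have negligible probability:
\begin{itemize}
\item the failure of \eqref{speeds};
\item the presence of two atoms within $3\rho$ of $X$ at time $t_j$, whose probability is at most $C(N\rho^2)^2\le Ch\eps^{1/20}$;
\item a collision of the body during the step while $Y_j^r\notin\cS$, by \eqref{flux}.
\end{itemize}
Outside these events, $O^r_j$ has at most one element. During the step the body then evolves alone with this atom, or freely if there is none.

Thus, with negligible probability of failure, the step is the transition of the ideal chain driven by the set $O^1_j\cup O_j^2$, which has at most one element. Take any function of $\bY_{j+1}$ bounded by $1$, and subtract its value for a step without collision. The difference is a sum over $O^1_j$ plus a sum over $O_j^2\setminus U(Y^1_j)$, up to a negligible error in $L^1$. Apply \eqref{mean} to the first sum, and its counterpart for copy 2 to the second.

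This shows that the conditional law of the next state given $\bY_j$ differs from the ideal kernel by $O(h\alpha^{10})$ in mean total variation. Summing over the $2\tau/h$ steps proves the proposition. \qed

\section{Separation of the two bodies}\label{separation}

From now on the angles are independent and uniform on $[0,\zeta]$. In this section we consider the ideal chain, and the prefix $\delta$ denotes the difference between the two bodies. A step is \emph{active} if an atom is drawn. It is \emph{close} if $|\delta X|\le2\rho$ at its beginning.

\begin{prop}\label{propsep}
If $c_0$ is small enough, the expected total duration of the close steps in $[\tau,2\tau]$ is at most $C\alpha^2\tau$.
\end{prop}

\begin{proof}
We write $f\lesssim g$ for $f\le\alpha^{-C}g$, with $C$ depending only on $J$. We write $f\approx g$ if $f\lesssim g\lesssim f$. The constant $c_0$ is chosen so that all these factors $\alpha^{-C}$ are at most $\eps^{-1/100}$.

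\step{1}{Exceptional events} Call a collision \emph{clean} if
$$|b|\ge\alpha^2,\qquad\alpha^{9/10}\le|v|\le\alpha^{-1},\qquad\alpha^4h\le s\le(1-\alpha^4)h .$$
In $\cS$, a clean collision is not slow. While the bodies are in $\cS$, a step is active with conditional probability of order $h\alpha^{-2}$. Given that it is active, \eqref{nu} shows that it produces an unclean collision with probability $O(\alpha^{27/10})$. The mean number of active steps is $O(\alpha^{-1/2})$. So, outside an event of probability $O(\alpha^2)$:
\begin{itemize}
\item both bodies stay in $\cS$ (by Proposition \ref{TV});
\item there are at most $\alpha^{-1}$ active steps, and all collisions are clean;
\item the first $J$ active steps end before time $\tau$, and are at least $\alpha^5$ apart from each other and from time $0$;
\item $|V|\ge\alpha$ initially, and the two angles at time $0$ differ by at least $\alpha^2\zeta$.
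\end{itemize}

\step{2}{Amplification} Put $d_m=\zeta\eps^{-m}$. We show by induction on $m\le J$ that, at the end of the $m$-th active step,
\begin{equation}\label{induction}
|\delta V|\approx d_m,\qquad|\delta\Omega|\lesssim d_m,\qquad|\delta X|+\ell|\delta\Theta|\lesssim hd_m .
\end{equation}
Each stage adds $O(\alpha^3)$ to the probability of failure. For $m=0$, that is, just after the first kick, \eqref{induction} follows from Step 1.

Assume \eqref{induction} for some $m<J$, and write $d=d_{m+1}\le\eps^{1/10}$. The bodies then fly freely for a time between $\alpha^5$ and $\tau$. During the next active step, before the collision, $D=\delta X/\ell$ therefore satisfies
$$|D|\approx d,\qquad|\delta\Theta|\lesssim d .$$
Both $D$ and $\delta\Theta$ vary by $\lesssim hd$ during this step.

The atom has a clean collision $(s,\psi,v)$ with one of the bodies. By symmetry we take it to be the first, with state $(X,\Theta,V,\Omega)$ at time $s$ and normal $n=n(\phi)$. The atom touches the second body at time $s+\eps\sigma$, with normal $n(\phi+\chi)$, if
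$$\sigma v=D+\alpha\sigma(V+\delta V)+r\big(\phi+\chi,\Theta+\delta\Theta+\alpha\sigma(\Omega+\delta\Omega)\big)-r(\phi,\Theta).$$
Put $\mathbf k=\partial_\Theta r(\phi,\Theta)$ and $u=v-\alpha V-\alpha\Omega\mathbf k$, so that $u\cdot n=b$. The linear part of the equation in $(\sigma,\chi)$ is $\sigma u-\varrho\chi n^\perp$, and its determinant has modulus $\varrho|b|\gtrsim1$. The implicit function theorem gives a solution with $|\sigma|+|\chi|\lesssim d$ and
\begin{equation}\label{chi}
-\varrho\,b\,\chi=u\wedge(D+\delta\Theta\,\mathbf k)+O(\alpha^{-C}d^2).
\end{equation}
This contact occurs within the step, and is incoming and not slow. By Lemma \ref{direct} it is the only collision with the second body.

Given that the step is active, the parameters $(s,\psi,v)$ have density at most $Ch^{-1}(1+|v|)M_\beta(v)$. Fix $\psi$. Then $\mathbf k=R_{\Theta(s)}\mathbf k_0(\psi)$ turns at constant speed, and makes many turns during the step since $h|\Omega|/\ell\to\infty$. A point of a circle centered at the origin lies within $2\alpha^3|D|$ of $-D$ only for a fraction $O(\alpha^3)$ of the angles. The variations of $D$ and $\delta\Theta$ are much smaller than $\alpha^3|D|$. Hence
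$$|D+\delta\Theta\,\mathbf k|\ge\alpha^3|D|$$
except with probability $O(\alpha^3)$.

Now fix $s$ as well. The vector $u$ is a translate of $v$, so
$$|u\wedge(D+\delta\Theta\,\mathbf k)|\ge\alpha^3|D+\delta\Theta\,\mathbf k|$$
except with probability $O(\alpha^3)$. By \eqref{chi}, $|\chi|\approx d$.

By \eqref{laws}, the two jumps of $V$ are parallel to $n(\phi)$ and $n(\phi+\chi)$, and the first has size at least $\alpha^3$. They differ by at least $\alpha^3|\sin\chi|\approx d$. On the other hand, the two jumps of $P$ differ by $\lesssim d$, because \eqref{laws} is smooth in the parameters. The earlier value of $\delta P$ is $\lesssim\eps d$ and is negligible. Finally, at the end of the step,
$$|\delta X|+\ell|\delta\Theta|\lesssim d_m+\eps|\sigma|+hd\lesssim hd .$$
This proves \eqref{induction} for $m+1$. Since $d_J=\eps^{1/10}$, we have $|\delta V|\ge\eps^{1/5}$ after the $J$-th active step.

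\step{3}{The bodies stay apart} Suppose that $|\delta V|\ge\eps^{1/5}$ at the end of an active step. The kick at time $\tau$ changes $\delta V$ by $o(\eps^{1/5})$, and the bodies move by $o(1)$ during $[0,2\tau]$. So the close steps before the next active step last at most $C\rho\eps^{-1/5}=C\eps^{1/2}$ in total. One of them is active with probability at most $C\alpha^{-2}\eps^{1/2}$.

In an active step which is not close, the two sets $U$ are disjoint. Only one body is hit, and its velocity jumps by a vector of length $2\alpha|b|/(1+A)$. For the new value of $|\delta V|$ to be below $\eps^{1/5}$, the variable $b$ must lie in an interval of length $C\eps^{1/5}/\alpha$ determined by $\psi$ and the past. This has probability at most $C\eps^{1/5}/\alpha$.

We repeat this argument for at most $\alpha^{-1}$ active steps. Outside an event of probability $O(\alpha^2)$, the close steps in $[\tau,2\tau]$ thus last at most $C\alpha^{-1}\eps^{1/2}\le\alpha^2\tau$ in total.
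\end{proof}

\section{Convergence to the Ornstein--Uhlenbeck process}\label{limit}

\subsection{One step of the ideal chain}

Fix $\varphi\in C_c^\infty(\R^3)$. Let $\Pi_j\varphi(Y)$ be the mean of $\varphi(P_{j+1})$ for one body of the ideal chain, given $Y_j=Y$ and the angles. We claim that
\begin{equation}\label{onestep}
\Pi_j\varphi(Y)-\varphi(P)=h\,\cL\varphi(P)+O(h\alpha^{1/2}),\qquad Y\in\cS .
\end{equation}
The computation is that of \cite[Section 8]{BGS}. A kick contributes $O(\zeta)$. Slow collisions contribute $O(h\alpha^{9/10})$ by \eqref{slow}, and the cutoff $|v|\le\log N$ is negligible.

For the other collisions we use \eqref{nu} and expand $\varphi(P')$ by \eqref{laws}. With $W=V\cdot n-\Omega H'$,
$$\int b_-^2M_\beta\,dv=\frac1{2\beta}+\frac{\gamma\alpha}2W+O(\alpha^2w^2),\qquad\int b_-^3M_\beta\,dv=\frac\gamma{2\beta}+O(\alpha w).$$
The term of order $1/\alpha$ vanishes because $\int e\,\varrho\,d\psi=0$, and $A=O(\alpha^2)$. Up to $O(h\alpha^{1/2})$, what remains is
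$$\gamma\int_0^hds\int\Big(-W\,e\cdot\nabla\varphi+\frac1\beta(e\cdot\nabla)^2\varphi\Big)\varrho(\psi)\,d\psi,\qquad n=n(\psi+\Theta(s)).$$
The integrand is periodic in $s$, with period $2\pi\ell/|\Omega|=o(h\alpha^2)$. Averaging over $\Theta$ replaces $n\otimes n$ by $\mathrm{Id}/2$ and removes the terms linear in $n$. This gives \eqref{onestep}.

Outside $\cS$ the body moves freely, so $|\Pi_j\varphi(Y)-\varphi(P)|\le Ch$ for all $Y$. The increments $\Delta_j=\varphi(P_{j+1})-\Pi_j\varphi(Y_j)$ are martingale differences for the ideal chain. A collision which is not slow changes $P$ by at most $C\alpha(1+|v|)$. So \eqref{nu} and \eqref{slow} give
\begin{equation}\label{moments}
\E\big[\Delta_j^2\,\big|\,\bY_j\big]\le Ch,\qquad\E\big[|\Delta_j|^3\,\big|\,\bY_j\big]\le Ch\alpha^{9/10}.
\end{equation}

\subsection{Loss of memory}

Consider the kicked dynamics on $[0,T]$, started from $\mu_N$. Let $\cF_k$ be the $\sigma$-field generated by the initial configuration and $\omega_1,\dots,\omega_k$. For a grid time $t\in[k\tau,(k+1)\tau]$, put
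$$G_k(t)=\varphi(P(t))-\varphi(P(k\tau))-h\sum_{k\tau\le t_j<t}\cL\varphi(P(t_j)),\qquad G_k=G_k((k+1)\tau).$$

\begin{prop}\label{memory}
We have
$$\E\max_t|G_k(t)|^3\le C\tau^{3/2},\qquad\text{and, for }k\ge2,\qquad\E\big|\E[G_k\,|\,\cF_{k-2}]\big|\le C\alpha^{1/4}\tau .$$
\end{prop}

\begin{proof}
By stationarity and the Markov property, we may use the setting of Section \ref{copies}. The window is then $[\tau,2\tau]$, and the conditioning is on the configuration $Z(0^-)$.

Let $\cM=\sum_{\tau\le t_j<2\tau}\Delta_j$. We regard it as a function of the path of one body and of its angles. As such it is bounded by a constant, and it also makes sense for the kicked dynamics. By \eqref{onestep}, if the path stays in $\cS$, then $G$ and $\cM$ differ by $O(\alpha^{1/2}\tau)$. The same is true of their partial sums.

For the ideal chain, Rosenthal's martingale inequality \cite[Theorem 2.11]{HH} and \eqref{moments} bound the third moment of the largest partial sum of $\cM$ by
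$$C\big(\tau^{3/2}+\tau\alpha^{9/10}\big)\le C\tau^{3/2}.$$
Proposition \ref{TV} transfers this bound to the kicked dynamics, which proves the first estimate.

The two copies are independent given $Z(0^-)$, so that
$$\E\Big[\big(\E[\cM\,|\,Z(0^-)]\big)^2\Big]=\E[\cM^1\cM^2].$$
By Proposition \ref{TV} we may compute the right-hand side in the ideal chain, with an error $O(\alpha^{10})$. There it equals $\sum_j\E[\Delta_j^1\Delta_j^2]$. In a close step the conditional covariance is at most $Ch$, by \eqref{moments}. In any other step the two bodies are hit on disjoint events, so the covariance is minus the product of the two mean jumps, which is $O(h^2)$. Proposition \ref{propsep} gives
$$\E[\cM^1\cM^2]\le C\big(\alpha^2\tau+h\tau+\alpha^{10}\big)\le C\alpha^{1/2}\tau^2 .$$
The second estimate follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

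We first treat the kicked dynamics started from $\mu_N$, with $P$ sampled at the times $t_j$.

\step{1}{Tightness} By Proposition \ref{memory}, the sum of the $|\E[G_k|\cF_{k-2}]|$ over $2\le k\le T/\tau$ tends to $0$ in $L^1$. Moreover $\E\max_{k,t}|G_k(t)|^3\le C\tau^{1/2}$.

The variable $G_k$ is $\cF_{k+1}$-measurable. So, along each residue class of $k$ modulo $3$, the variables $D_k=G_k-\E[G_k|\cF_{k-2}]$ are martingale differences. The inequalities of Burkholder and Minkowski give
$$\E\Big|\sum_{i\le k<i'}D_k\Big|^3\le C\big((i'-i)\tau\big)^{3/2}.$$
By Kolmogorov's criterion, $\varphi(P)$ is tight and its limits are continuous. This holds for every $\varphi\in C_c^\infty(\R^3)$. Hence $P$ is tight as a process in the one-point compactification of $\R^3$ \cite[Theorem 3.9.1]{EK}, with continuous limits.

\step{2}{The martingale problem} Let $s<t$, and let $\Phi$ be a bounded continuous function of $Y(0)$ and of the path of $P$ up to time $s$. Proposition \ref{memory} gives $\E[\Phi G_k]=O(\alpha^{1/4}\tau)$ when $(k-2)\tau\ge s$. The finitely many windows near $s$ and $t$ contribute $O(\tau^{1/2})$. Thus every limit satisfies
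$$\E\Big[\Phi\Big(\varphi(P(t))-\varphi(P(s))-\int_s^t\cL\varphi(P(u))\,du\Big)\Big]=0 .$$
The martingale problem for $\cL$ is well posed and its solution does not explode. By localization \cite[Section 4.6]{EK}, the pair $(Y(0),P)$ converges in law. In the limit, $Y(0)$ has density $\bar M$, and given $Y(0)$ the process $P$ is the diffusion \eqref{generator}.

\step{3}{Return to the true dynamics} By Proposition \ref{propshadow}, the same convergence holds for the true dynamics sampled at the times $t_j$. On a regular trajectory the body has at most one collision per step, by \eqref{isolation}. So $P$ differs from its sampled version by at most the largest jump of the latter, which tends to $0$ in probability.

The convergence of $X=X(0)+\int V$ follows. Finally, multiplying by $g_0(Y(0))$ gives the theorem when $g_0$ is bounded and continuous. The general case follows by approximation in $L^1(\bar M)$. \qed

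\subsection{Proof of Theorem \ref{obstruction}}

We use Mazur's argument \cite{Ma}. The total momentum $\mathbf p=V+\alpha\sum_iv_i$ is conserved. Under $\mu_N$,
$$\E[V(t)\cdot\mathbf p]=\frac2\beta,\qquad\E|\mathbf p|^2=\frac2\beta\,(1+N\alpha^2).$$
By the Cauchy--Schwarz inequality,
$$\E\Big|\frac1T\int_0^TV(t)\,dt\Big|^2\ge\frac2{\beta(1+N\alpha^2)} .$$
Each $V(t)$ is Gaussian, so the variable on the left is uniformly integrable, and convergence in law would imply convergence of its mean. For the stationary process $\mathcal V$, this mean is at most $8/(\beta\gamma LT)$. If $N\alpha^2$ is bounded, we get a contradiction for large $T$.

Finally, $V(t)-V(0)=\alpha\sum_i(v_i(0)-v_i(t))$ has $L^2$ norm at most $C\alpha\sqrt N$. This proves the second statement. \qed

\section{Conclusion and open problems}\label{conclusion}

For analytic bodies, Theorems \ref{main} and \ref{obstruction} show that the Ornstein--Uhlenbeck description holds down to one power of $N$ and fails below another. In particular it fails for a body of macroscopic size in this scaling, that is, for $\alpha$ of order $\eps$. The gas is then lighter than the body.

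The natural conjecture is that the convergence holds for every smooth body with positive curvature as soon as $\alpha\to0$ and $N\alpha^2\to\infty$. We have not proved it. Our argument relies on the instability of the motion of the body alone, through the amplification in Section \ref{separation}. Near $\alpha=N^{-1/2}$ one would presumably also need the mixing of the gas itself.

The condition on $\fm$ is used only to obtain \eqref{kappa}. Removing it requires another way of excluding small eigenvalues of $\cQ$. We have also not extended the $L^1$ comparison with the linear Boltzmann equation of \cite[Theorem 1.1]{BGS} to macroscopic times, nor treated three dimensions.

\appendix

\section{Cluster estimates}\label{appA}

We prove Lemma \ref{cluster} by integrating over successive mergers, as in \cite{BGSS}.

For (i), follow the union of the two graphs in time, and record the $k-1$ collisions which merge two components. They form a tree, and the initial relative positions along its edges are coordinates of unit Jacobian. Before the $i$-th merger, the two components involved evolve autonomously in both runs. Their internal configurations are fixed by the previous coordinates, and the $i$-th coordinate translates one with respect to the other.

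Parametrize this coordinate by the time and angle of the contact. The Jacobian is $\eps/\alpha$ times the normal relative velocity. By conservation of energy, its integral over the angle, summed over all pairs and over both runs, is at most $C\eps k^{3/2}\cE^{1/2}/\alpha$. We integrate from the last merger to the first. The ordered times contribute $t^{k-1}/(k-1)!$, which proves (i).

For (ii), apply the same argument to the folded run of the body and $k$ atoms. It lasts at most $4\tau$, commutes with translations, and conserves $\cE=\sum|v_i|^2+|V|^2+I\Omega^2$. There are $k$ mergers. Those involving the body add at most $C(\ell k^{1/2}+\eps k)\cE^{1/2}/\alpha$ to the sum above. The Gaussian mean of $\cE^{k/2}$ is at most $(Ck)^{k/2}$. The component of the body evolves autonomously, and $\mu_n\le C\pi_n$. So the probability that this component has exactly $k$ atoms is at most
$$C\,\frac{N^k}{k!}\,\frac{\big(C\theta(\eps k^2+\ell k)\big)^k}{k!}\le\Big(C\theta\Big(1+\frac1{\alpha k}\Big)\Big)^k .$$
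Summing over $k\ge\alpha^{-1}+\log N$ gives $O(\eps^{10})$, since $\theta\to0$. \qed

\section{Direct recollisions}\label{appB}

We prove Lemma \ref{direct}. Measure lengths in units of $\ell$ and times in units of $\eps$. In the frame of the body, a free atom follows
$$y(s)=R_{-\Theta-\alpha\Omega s}(y_0+su),\qquad u=v-\alpha V .$$
Let $d(y)$ be the distance to the $\alpha/2$-neighborhood of $\Sigma$. Suppose that there are two consecutive contacts. Between them $|y|\le C$, since $|y|$ is a convex function of $s$, and $d(y(s))$ has an interior maximum. At this maximum $\dot y$ is tangent to a level curve of $d$, whose curvature is bounded below. Hence
$$\frac{d^2}{ds^2}d(y(s))\ge c|\dot y|^2-|\ddot y|\ge c\big(|u|-C\alpha w\big)_+^2-C\alpha w\big(|u|+\alpha w\big).$$
The right-hand side is positive if $|v|>C_1\alpha w$ with $C_1$ large, which is a contradiction.

This excludes a collision in the past when $C_*\ge C_1$. If $C_*$ is large, \eqref{laws} gives $|v'|\ge|v|/2$ and $w'\le Cw+C\alpha|v|$. So the outgoing velocities also satisfy $|v'|>C_1\alpha w'$ for small $\alpha$, which excludes a collision in the future. \qed

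\end{document}
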